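\documentclass{amsart}
\usepackage{amssymb}

\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\A{{\mathbf A}}
\def\PP{{\mathbf P}}
\def\Oc{{\mathcal O}}
\def\X{{\mathcal X}}
\def\W{{\mathcal W}}
\def\g{{\mathfrak g}}
\def\Gal{\mathrm{Gal}}
\def\GL{\mathrm{GL}}
\def\Sp{\mathrm{Sp}}
\def\SO{\mathrm{SO}}
\def\disc{\mathrm{disc}}
\def\ld{\mathrm{ld}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\title[Hypersurfaces with big adelic monodromy]{Hypersurfaces of prime degree with big adelic monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be an odd prime and $n\ge 2$, with $(n,p)\ne(2,3)$. We construct an open set of smooth $n$-dimensional hypersurfaces of degree $p$ over $\Q_p$ whose whole primitive $\ell$-adic cohomology is an absolutely irreducible representation of the inertia group, for every $\ell\neq p$. We deduce that a positive proportion of the $n$-dimensional hypersurfaces of degree $p$ over $\Q$ satisfy the analogue of Serre's adelic open image theorem, and that infinitely many of them satisfy the Mumford--Tate conjecture for all primes $\ell$ simultaneously. This covers quintic threefolds and cubics of every dimension $n\geq 3$.
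\end{abstract}

\maketitle

\section{Statements}
\label{intro}

Throughout the paper, $p$ is an odd prime and $n\ge 2$ is an integer. We exclude the pair $(n,p)=(2,3)$, since cubic surfaces have finite monodromy. Put
$$M=\frac{(p-1)^{n+1}+(-1)^n}{p},\qquad N=(p-1)M .$$
The absolute Galois group of a field $k$ is denoted by $\Gal(k)$. The closure of the commutator subgroup of a profinite group $G$ is denoted by $G'$.

Let $U$ be the variety of forms $F$ of degree $p$ in $n+2$ variables that define smooth hypersurfaces $X_F\subset\PP^{n+1}$. It is the complement of the zero set of the discriminant $\disc(F)$, which we normalize to be a primitive, absolutely irreducible integral polynomial in the coefficients of $F$. Densities of sets of integral forms are taken with respect to the largest absolute value of a coefficient.

Let $F\in U(k)$, where $k$ has characteristic zero, and let $X=X_F$. For a prime $\ell$ we write $T_\ell$ for the primitive part of $H^n(X_{\bar k},\Z_\ell)$ if $n$ is odd, and of $H^n(X_{\bar k},\Z_\ell(n/2))$ if $n$ is even. It is a free $\Z_\ell$-module of rank $N\ge 10$. Put
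$$V_\ell=T_\ell\otimes\Q_\ell,\qquad \bar V_\ell=T_\ell/\ell T_\ell .$$
The cup product is a nondegenerate form on $T_\ell$, which is perfect for $\ell\ne p$. For odd $n$ it is alternating and $\Gal(k)$ acts by similitudes; in this case we put $S_\ell=\Sp(T_\ell)$. For even $n$ it is symmetric and $\Gal(k)$ acts by isometries. In this case we put $S_\ell=\SO(T_\ell)$ if $\ell\mid 2p$; for the other primes, $S_\ell$ is the preimage in $\SO(T_\ell)$ of the commutator subgroup $\Omega(\bar V_\ell)$ of the orthogonal group of $\bar V_\ell$. Let
$$G_\ell\subset\GL(T_\ell),\qquad G\subset\prod_\ell \GL(T_\ell)$$
be the images of $\Gal(k)$. We always have $G'\subset\prod_\ell S_\ell$.

\begin{defn}
We say that $X$ has {\sl big $\ell$-adic monodromy} if $G_\ell$ contains an open subgroup of $S_\ell$. We say that $X$ has {\sl big adelic monodromy} if $G'$ is open in $\prod_\ell S_\ell$.
\end{defn}

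The Zariski closure of the topological monodromy group of the universal family over $U(\C)$, or of a Lefschetz pencil, is the full symplectic or orthogonal group (\cite[Sect. 4.4]{WeilII}, \cite{Beauville}). Serre's $\ell$-adic version of Hilbert's irreducibility theorem \cite[Sect. 10.6 and Ch. 13]{SerreMW} therefore gives the following.

\begin{thm}[Serre]
\label{HIT}
Fix a prime $\ell$. The forms $F\in U(\Q)$ for which $X_F$ does not have big $\ell$-adic monodromy make up a thin set; in particular, the integral ones have density zero. The same holds within a Lefschetz pencil defined over $\Q$.
\end{thm}

The thin set depends on $\ell$, and a countable union of thin sets may be all of $U(\Q)$. Serre's conjectures on motivic Galois representations \cite{SerreMot} (see also \cite{HL}) predict that big monodromy at one prime implies big adelic monodromy. Implications of this kind are known for abelian schemes \cite{Cadoret} and for Shimura varieties of abelian type \cite[Th. 4.3]{CM}, where they rest on the theorems of Faltings. For hypersurfaces that are not governed by abelian varieties there is no such input. To our knowledge, it has remained open whether there is even one quintic threefold over a number field with big $\ell$-adic monodromy for all $\ell$. Baldi, Binyamini and Urbanik \cite{BBU} recently found many hypersurfaces over number fields that satisfy the Tate and Mumford--Tate conjectures, but again for a finite set of primes $\ell$ chosen in advance.

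The purpose of this paper is to solve this existence problem for all hypersurfaces of prime degree, with no restriction on the dimension. Here is the main result.

\begin{thm}
\label{main}
The integral forms $F\in U(\Q)$ for which $X_F$ has big adelic monodromy have positive lower density. For each of them, $X_F$ has big $\ell$-adic monodromy for every prime $\ell$, and $G_\ell\supset S_\ell$ for all but finitely many $\ell$.
\end{thm}

The difficulty is to exclude a decomposition of $V_\ell$ for all $\ell$ at once. We do this at the single prime $p$.

\begin{thm}
\label{local}
There is a nonempty open subset $\W\subset U(\Q_p)$, stable under scaling, with the following property. For every $F\in\W$ and every prime $\ell\ne p$, the inertia subgroup of $\Gal(\Q_p)$ acts absolutely irreducibly on both $V_\ell$ and $\bar V_\ell$.
\end{thm}

This leads to a criterion for independence of $\ell$ that applies to individual hypersurfaces.

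\begin{thm}
\label{criterion}
Let $F\in U(\Q)$ be an integral form with the following properties.
\begin{itemize}
\item[(i)] $F\in\W$.
\item[(ii)] At least two primes divide $\disc(F)$ exactly once.
\item[(iii)] $X_F$ has big $p$-adic monodromy.
\end{itemize}
Then $X_F$ has big adelic monodromy.
\end{thm}

\begin{ex}
\label{quintic}
Let $n=3$ and $p=5$, so that $N=204$. Let $B$ be any nonsingular quintic form over $\Z_5$ that is congruent modulo $5^6$ to
$$5^3X_0^4(X_1+X_2)+5^4(X_1^4X_2+X_2^4X_3+X_3^4X_0)+5^5X_1^5 .$$
Then $y^5-B$ lies in the set $\W$ constructed below.
\end{ex}

\begin{rem}
The hypersurfaces in $\W$ degenerate to inseparable covers of projective space. Such degenerations were used by Koll\'ar \cite{Kollar} to prove irrationality. For curves, the wild monodromy of $p$-cyclic covers of the line was studied by Lehr and Matignon \cite{LM}. Local conditions that force irreducibility for all $\ell$ appear in \cite{KLS} for automorphic representations and in \cite{AD} for hyperelliptic jacobians. The passage from irreducibility to big monodromy, by means of the rank one operator attached to a node, follows Hall \cite{Hall} and Zarhin \cite[Sect. 4]{Zarhin}, who treat abelian varieties. The main new ingredient here is Theorem \ref{local}.
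\end{rem}

In Section \ref{vanishing} we compute the vanishing cycles of a $p$-cyclic cover at a critical point of the branch form. In Section \ref{critical} we construct a form with $M$ conjugate critical points and show that the Kummer characters of its critical values are distinct. Theorem \ref{local} is proved in Section \ref{wild}. Section \ref{groups} contains the necessary group theory, and Theorems \ref{criterion} and \ref{main} are proved in Section \ref{proofs}. Section \ref{conclude} deals with the Tate and Mumford--Tate conjectures and with the limits of the method.

\section{Vanishing cycles of cyclic covers}
\label{vanishing}

Let $K$ be the completion of the maximal unramified extension of $\Q_p$. We identify $I=\Gal(K)$ with the inertia group of $\Q_p$ and write $P$ for its wild inertia subgroup. For a finite extension $E\subset\bar K$ of $K$ we write $\Oc_E$ for its ring of integers and put $P_E=P\cap\Gal(E)$. This group does not change under tame extensions of $E$. Let $v$ be the valuation of $\bar K$; it will be normalized in Section \ref{critical}. In this section cohomology has coefficients in $\Lambda=\bar\Q_2$. The pro-$p$ group $P_E$ acts on all the spaces below through finite quotients, hence semisimply.

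\begin{lem}
\label{node}
Let $E$ contain a primitive $p$th root of unity $\zeta_p$. Let $Y$ be a smooth hypersurface $y^p=B(t_0,\dots,t_n)$ over $E$. Suppose that
$$B(1,t_1,\dots,t_n)=1+\lambda^p\varphi(t_1,\dots,t_n),$$
where $\lambda\in E$ satisfies $0\le v(\lambda)<v(\zeta_p-1)$, the polynomial $\varphi\in\Oc_E[t_1,\dots,t_n]$ has no terms of degree $\le1$, and the quadratic part of $\varphi$ is nondegenerate over the residue field.

Then the primitive part of $H^n(Y_{\bar K},\Lambda)$ contains a nonzero $P_E$-invariant vector on which the covering group $\mu_p$ acts by a nontrivial character.
\end{lem}

\begin{proof}
Substitute $y=t_0+\lambda\eta$. In the chart $t_0=1$ the equation becomes
$$R(\eta)=\varphi(t),\qquad R(\eta)=\prod_{\zeta\in\mu_p}\Bigl(\eta-\frac{\zeta-1}{\lambda}\Bigr).$$
The polynomial $R$ is integral and reduces to $\eta^p$. The homogenized equation defines a flat projective model $\X$ of $Y$ over $\Oc_E$. The group $\mu_p$ acts on $\X$ by $\eta\mapsto\zeta\eta+\lambda^{-1}(\zeta-1)t_0$, and so acts trivially on the closed fiber $\X_s$. The origin $o$ is an isolated singular point of $\X_s$.

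Consider the exact sequence of vanishing cycles \cite[Exp. XIII]{SGA7}
$$H^i(Y_{\bar K},\Lambda)\to H^i(\X_s,R\Phi\Lambda)\to H^{i+1}(\X_s,\Lambda).$$
It is equivariant for $\mu_p\times P_E$, which acts trivially on the last term. The stalk $(R^i\Phi\Lambda)_o$ is a direct summand of the middle term. Nontrivial characters of $\mu_p$ occur in $H^*(Y_{\bar K},\Lambda)$ only in the primitive part of degree $n$. It is therefore enough to show that some character $\chi\otimes 1$ of $\mu_p\times P_E$, with $\chi\neq1$, has nonzero multiplicity in the virtual representation
$$[\Phi_o]=\sum_i(-1)^i[(R^i\Phi\Lambda)_o].$$

Since $2$ is invertible and the residue field is algebraically closed, completing squares gives an \'etale change of the variables $t_1,\dots,t_n$ at the origin that turns $\varphi$ into the split form $Q_n=t_1t_2+t_3t_4+\cdots$, whose last term is $t_n^2$ if $n$ is odd. This change does not involve $\eta$, so it commutes with $\mu_p$. Thus we may compute $[\Phi_o]$ on
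$$Z=\{R(\eta)t_0^2=Q_n(t)\}\subset\A^1_{\Oc_E}\times\PP^n .$$
This scheme is smooth over $\Oc_E$ away from $o$, and its projection $h$ to the $\eta$-line is proper. Hence $[\Phi_o]$ is the class of the vanishing cycles of $Rh_*\Lambda$ at $\eta=0$.

That class is additive in the strata of $Z$, if we use direct images with compact support, and constant sheaves on the $\eta$-line contribute nothing. The stratum $t_0=0$ is the product of the $\eta$-line and a smooth quadric. In the chart $t_0=1$, the stratum $t_1\ne0$ is the product of the $\eta$-line and $\mathbf G_m\times\A^{n-2}$. Both give constant sheaves. The remaining stratum $t_1=0$ is $\A^1\times\{R(\eta)=Q_{n-2}\}$. Tate twists are trivial over $E$. So we may replace $n$ by $n-2$, and ultimately by $0$ or $1$.

For $n=0$ the vanishing cycles are the functions on the set of roots of $R$, modulo constants. The roots lie in $E$ and $\mu_p$ permutes them simply transitively, so we are done.

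For $n=1$ we have the curve $t^2=R(\eta)$. Its usual proper model is smooth at infinity, and the closed fiber $t^2=\eta^p$ has the same cohomology as $\PP^1$. So the vanishing cycles are the $H^1$ of the generic fiber. This space has dimension $p-1$. It has no $\mu_p$-invariants, since the quotient curve is the $t$-line. All points of order $2$ of the jacobian are rational over $E$, because $R$ splits over $E$. Hence $\Gal(E)$ acts on $H^1$ through a pro-$2$ group, and $P_E$ acts trivially.
\end{proof}

\section{Critical points and Kummer characters}
\label{critical}

Let $e$ be the largest power of $p$ that divides $n+1$. Since
\begin{equation}
\label{eqM}
(-1)^npM=1-(1-p)^{n+1},
\end{equation}
we have $M=em$ with $m$ prime to $p$. Also, $M$ is prime to $p-1$; in particular, $m$ is odd. Our assumptions on $(n,p)$ give $(p-1)^{n+1}-1>p(n+1)$. Hence $M>n+1\geq e$, and so
$$m\ge3 .$$
Let $\varpi^m=p$ and $L=K(\varpi)$. This is a tame Galois extension of $K$ of degree $m$. We normalize $v$ by $v(\varpi)=1$, so that $v(p)=m$.

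Consider the form
$$B^*(x_0,\dots,x_n)=\sum_{i=0}^{n}x_i^{p-1}x_{i+1}+\varpi x_0^{p-1}x_2+\varpi^{m-1}x_1^p ,$$
where indices are taken modulo $n+1$. By \eqref{eqM} there are integers $0\le w_i<m$ with
$$pw_1\equiv1,\qquad w_{i+1}\equiv(1-p)w_i\pmod m\quad\text{for all } i\in\Z/(n+1)\Z.$$
The numbers $(p-1)w_i+w_{i+1}$, $\ 1+(p-1)w_0+w_2$ and $m-1+pw_1$ are then divisible by $m$. So the substitution $x_i=\varpi^{w_i}X_i$ turns $B^*$ into a form with coefficients in $\Z$.

Fix any {\sl nonsingular} form $B\in\Z_p[X_0,\dots,X_n]$ of degree $p$ that is congruent to this integral form modulo $p^{p+1}$. (In Example \ref{quintic}, $m=51$ and $(w_0,\dots,w_3)=(28,41,40,44)$.) Written in the variables $x_i$, the form $B$ has coefficients in $\Oc_L$ and is congruent to $B^*$ modulo $p$. Setting $x_0=1$ in it, we get a polynomial $f\in\Oc_L[x_1,\dots,x_n]$ with
\begin{equation}
\label{eqf}
f\equiv u_0+\dots+u_n+\varpi x_2+\varpi^{m-1}x_1^p\pmod p,
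\end{equation}
where $u_i=x_i^{p-1}x_{i+1}$ and $x_0=x_{n+1}=1$.

\begin{lem}
\label{crit}
The polynomial $f$ has a critical point $c=(c_1,\dots,c_n)$ that reduces to $(1,\dots,1)$ and satisfies $[L(c):L]=e$. The quantities
$$b=f(c),\qquad \rho=\frac{\varpi c_2+(m-1)\varpi^{m-1}c_1^p}{b}$$
have the following properties.
\begin{itemize}
\item[(i)] Suppose $e=1$. Then the Hessian matrix of $f$ at $c$ is invertible over $\Oc_L$, the element $b$ is a unit, and $\rho\equiv\varpi/(n+1)\pmod{\varpi^2}$.
\item[(ii)] Suppose $e>1$. Then the Hessian matrix has elementary divisors $1,\dots,1,\varpi$, we have $v(b)=1$, and
$$\rho\equiv-1-m\varpi^{m-2}c_1^{2p-2}\pmod{\varpi^{m-1}} .$$
The different of $L(c)/L$ has valuation $1$. Every conjugate $\tilde c\ne c$ of $c$ over $L$ is defined over a tame extension of $L(c)$ and satisfies $v(\tilde c_1-c_1)=1/(e-1)$.
\end{itemize}
\end{lem}

\begin{proof}
Put
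$$A=\Oc_L[[x_1-1,\dots,x_n-1]]/(\partial f/\partial x_1,\dots,\partial f/\partial x_n).$$
Modulo $p$, the equations $x_i\,\partial f/\partial x_i=0$ read
\begin{equation}
\label{equ}
u_1=u_0,\qquad u_2=u_1+\varpi x_2,\qquad u_i=u_{i-1}\quad(3\le i\le n).
\end{equation}
Put $r_i=x_{i+1}/x_i$. Then $r_0=u_0=x_1$ and $u_i/u_{i-1}=r_{i-1}^{p-1}r_i$. So \eqref{equ} is equivalent to
$$r_1=x_1^{1-p},\qquad r_2=(1+\varpi r_1)\,r_1^{1-p},\qquad r_i=r_{i-1}^{1-p}\quad(3\le i\le n).$$
The only relation among the $r_i$ is $r_0\cdots r_n=1$. Put $z=x_1-1$ and $s_k=\sum_{j=0}^{k-1}(1-p)^j$. We obtain
$$A/pA=(\Oc_L/p)[[z]]/(g),\qquad g(z)=(1+z)^{s_{n+1}}\bigl(1+\varpi(1+z)^{1-p}\bigr)^{s_{n-1}}-1 .$$
Here $s_{n+1}=(-1)^nem$ and $s_{n-1}\equiv n-1\pmod p$.

Modulo $\varpi$ the series $g$ has order $e$. Hence $\varpi$ and the $n$ partial derivatives form a regular sequence, and $A$ is free of rank $e$ over $\Oc_L$. Thus $A=\Oc_L[z]/(\gamma)$, where $\gamma$ is monic, $\gamma\equiv z^e\pmod\varpi$, and modulo $p$ the polynomial $\gamma$ is $g$ times a unit power series. A root $z_0=c_1-1$ of $\gamma$ gives a critical point $c$. By \eqref{eqf} and \eqref{equ},
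\begin{equation}
\label{eqb}
b\equiv(n+1)c_1+n\varpi c_2+\varpi^{m-1}c_1^p,\qquad c_2\equiv c_1^{2-p}\pmod p .
\end{equation}
The cokernel of the Hessian matrix over $A$ is $\Omega^1_{A/\Oc_L}\cong A/(\gamma'(z))$. If $e=1$, then $A=\Oc_L$ and (i) follows, because $m\ge3$.

Let $e>1$. Then $p\mid s_{n+1}$ and $s_{n-1}\equiv-2\pmod p$. Hence $v(g(0))=1$, so $\gamma$ is an Eisenstein polynomial and $A=\Oc_{L(c)}$. Logarithmic differentiation of $g+1$ gives
$$g'(z_0)\equiv-2\varpi c_1^{-p}(1+\varpi c_1^{1-p})^{-1}\pmod p .$$
So $v(\gamma'(z_0))=1$, which proves the claims about the Hessian and the different.

The polynomial $\gamma(z_0+T)/T$ is monic of degree $e-1$. Its other coefficients are divisible by $\varpi$, and its constant term has valuation $1$. After we substitute $T=\varpi^{1/(e-1)}T_1$ and divide by $\varpi$, it reduces to a separable polynomial $T_1^{e-1}+a$ with $a\ne0$. Hensel's lemma now gives the claims about $\tilde c$.

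Finally, \eqref{eqb} gives
$$b\equiv-\varpi c_2\pmod{\varpi^2},\qquad (\rho+1)b\equiv m\varpi^{m-1}c_1^p\pmod{\varpi^m}.$$
Dividing, and using $c_2\equiv c_1^{2-p}$, we obtain the formula for $\rho$.
\end{proof}

The field $L(c)$ has degree $M$ over $K$. Let $\Sigma$ be the set of its $M$ embeddings into $\bar K$ over $K$.

\begin{lem}
\label{kummer}
Let $(\sigma,i)$ and $(\tau,j)$ be distinct elements of $\Sigma\times\{1,\dots,p-1\}$. Then $\sigma(b)^i/\tau(b)^j$ is not a $p$th power in the compositum $E$ of $\sigma(L(c))$ and $\tau(L(c))$.
\end{lem}

\begin{proof}
Note that $E\supset L$. We first bound the ramification of $E/L$. For an extension $E_2/E_1$ of finite extensions of $K$, with different $\mathfrak D$ and uniformizers $\pi_2,\pi_1$, put
$$\ld(E_2/E_1)=v(\mathfrak D)+v(\pi_2)-v(\pi_1).$$
This quantity is additive in towers and vanishes for tame extensions. Hence it is unchanged by tame base change. It is also subadditive for composita. Indeed, this is true of $v(\mathfrak D)$, and the difference between $\ld$ and $v(\mathfrak D)$ tends to $0$ under tame base changes of growing degree. If $e=1$, then $E=L$. If $e>1$, then $\ld(L(c)/L)=1/e$ by Lemma \ref{crit}, and the same lemma gives
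\begin{equation}
\label{eqld}
\ld(E/L)\le 2/e<1,\qquad \ld(E/L)=1/e\ \text{ if }\sigma(\varpi)=\tau(\varpi).
\end{equation}

Let $\pi$ be a uniformizer of $E$. The ring $\Oc_E/p$ is a truncated polynomial ring in $\pi$ over $\bar\F_p$, so it carries the derivation $D=\pi\,d/d\pi$. For $a=\pi^ku\in E^*$, with $u$ a unit, put
$$\partial(a)=k+D(u)/u\in\Oc_E/p .$$
Then $\partial$ is a homomorphism that kills $p$th powers, and $D(a)=a\,\partial(a)$ for integral $a$. All conjugates of $\varpi$ have the same image under $\partial$, since they differ by $m$th roots of unity.

Write the Eisenstein polynomial of $\pi$ over $L$ as $\varepsilon(\varpi,T)$, where $\varepsilon(S,T)=T^k+Sh(S,T)$, $h\in\Oc_K[S,T]$ and $h(0,0)$ is a unit. Applying $D$ to $\varepsilon(\varpi,\pi)=0$, we get
$$\pi\,\varepsilon_T(\varpi,\pi)+\varpi\,\partial(\varpi)\,\varepsilon_S(\varpi,\pi)\equiv0\pmod p .$$
Here $\varepsilon_S(\varpi,\pi)$ is a unit, and the first summand has valuation $1+\ld(E/L)<m$. Hence
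$$v(\partial(\varpi))=\ld(E/L).$$

Next apply $D$ to $\sigma(b)=\sigma(f(c))$, using \eqref{eqf}. The partial derivatives with respect to the $x_k$ vanish at a critical point, so only the dependence on $\varpi$ contributes. We get $D(\sigma(b))=\sigma(b\rho)\,\partial(\varpi)$. Since $v(b)\le1$, it follows that
$$\partial(\sigma(b))\equiv\sigma(\rho)\,\partial(\varpi)\pmod{\varpi^{m-1}},$$
and likewise for $\tau$. If $\sigma(b)^i/\tau(b)^j$ were a $p$th power, we would therefore have
\begin{equation}
\label{eqineq}
v\bigl(i\sigma(\rho)-j\tau(\rho)\bigr)+\ld(E/L)\ge m-1 .
\end{equation}
Write $\tau(\varpi)=\xi\sigma(\varpi)$ with $\xi\in\mu_m$.

Suppose $e=1$. Since $m$ is prime to $p-1$, the element $i-j\xi$ is a unit unless $i=j$ and $\xi=1$, and that case is excluded. So the left side of \eqref{eqineq} is $1<m-1$.

Suppose $e>1$. We use Lemma \ref{crit}(ii) and \eqref{eqld}. If $i\ne j$, the left side of \eqref{eqineq} is less than $1$. If $i=j$ and $\xi\ne1$, then $\xi^{m-2}\ne1$ because $m$ is odd, and the left side is at most $m-2+2/e<m-1$. If $i=j$ and $\xi=1$, then $\sigma(c)$ and $\tau(c)$ are distinct and conjugate over $L$. Since $2p-2$ is prime to $p$, the left side equals
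$$m-2+\frac1{e-1}+\frac1e\le m-2+\frac56 .$$
In every case \eqref{eqineq} fails.
\end{proof}

\section{Wild inertia}
\label{wild}

For $\sigma\in\Sigma$ let $P_\sigma=P_{\sigma(L(c))}$ be the stabilizer of $\sigma$ in $P$. The group $P$ fixes $\mu_p$, so we have the Kummer character
$$\kappa_\sigma:P_\sigma\to\mu_p,\qquad g\mapsto g\bigl(\sigma(b)^{1/p}\bigr)/\sigma(b)^{1/p}.$$
We fix an embedding of $\mu_p$ into $\Lambda^*$.

\begin{lem}
\label{wildrep}
Let $X$ be the hypersurface $y^p=B$ over $\Q_p$. Then $V_2\otimes\Lambda$ is a direct sum of pairwise nonisomorphic irreducible representations of $P$, and $I$ permutes their isomorphism classes transitively.
\end{lem}

\begin{proof}
Consider the $N$ pairs $(P_\sigma,\kappa_\sigma^i)$ indexed by $\Sigma\times\F_p^*$. Conjugation by $g\in I$ takes the pair with index $(\sigma,i)$ to the pair with index $(g\sigma,i/\omega(g))$, where $\omega:I\to\F_p^*$ is the cyclotomic character. This action is transitive, because $\omega$ is onto and $M$ is prime to $p-1$.

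By Lemma \ref{kummer}, characters $\kappa_\sigma^i$ and $\kappa_\tau^j$ with distinct indices differ on $P_\sigma\cap P_\tau$. Indeed, an element that is not a $p$th power does not become one in a tame extension. By Mackey's criterion, each $\mathrm{Ind}_{P_\sigma}^P\kappa_\sigma^i$ is irreducible, and two of them are isomorphic exactly when their indices lie in the same $P$-orbit. The dimension of each is the size of the corresponding orbit. So we obtain a single $I$-orbit of irreducible representations of $P$, whose dimensions add up to $N$. Since $V_2\otimes\Lambda$ is a representation of $I$ of dimension $N$, it suffices to show that it contains one of them. By Frobenius reciprocity, we need a nonzero vector on which $P_{L(c)}$ acts by $\kappa^i$ for some $i\in\F_p^*$, where $\kappa$ is the Kummer character of $b$.

Put $E=L(c)(\varpi^{1/(p-1)})$. This is a tame extension of $L(c)$ that contains $\mu_p$ and $\varpi^{1/2}$. Let $Y$ be the hypersurface $y^p=B/b$ over $E$. We claim that Lemma \ref{node} applies to $Y$ in suitable linear coordinates with $t_0=x_0$.

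If $e=1$, take $t_i=x_i-c_i$ and $\lambda=1$. If $e>1$, then by Lemma \ref{crit}(ii) there are integral affine coordinates $z_1,\dots,z_n$ centered at $c$ in which
$$f=b+\varpi a_1z_1^2+a_2z_2^2+\dots+a_nz_n^2+(\text{integral terms of degree}\ge3),$$
where the $a_i$ are units. Put
$$\lambda=\varpi^{2/(p-1)},\quad\theta=\varpi^{p/(p-1)},\quad z_1=\theta t_1,\quad z_i=\theta\varpi^{1/2}t_i\quad(i\ge2).$$
Then $\theta^2=\lambda^p$ and
$$\frac fb=1+\lambda^p\,\frac{\varpi}{b}\Bigl(\sum_i a_it_i^2+\frac{\theta}{\varpi}\,\psi(t)\Bigr),$$
where $\psi$ is integral and has only terms of degree $\ge3$. Here $\varpi/b$ is a unit, $\theta/\varpi$ is integral, and
$$v(\lambda)=\frac2{p-1}<\frac m{p-1}=v(\zeta_p-1).$$
This proves the claim.

So the primitive cohomology of $Y$ has a nonzero $P_E$-invariant vector on which $\mu_p$ acts by a nontrivial character. Multiplication of $y$ by $b^{1/p}$ identifies $Y_{\bar K}$ with $X_{\bar K}$, and the two Galois actions differ by the action of $\mu_p$ through $\kappa$. Since $P_E=P_{L(c)}$, we obtain the required vector.
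\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Let $\W$ be the set of all $F\in U(\Q_p)$ for which the conclusion of Lemma \ref{wildrep} holds. It is nonempty and stable under scaling. Membership in $\W$ depends only on the character of $P$ on $V_2$. Since $P$ is a pro-$p$ group, this is the Brauer character of $\bar V_2$. The modules $\bar V_2$ form a finite locally constant sheaf on $U$. By Krasner's lemma, the isomorphism class of the Galois module $\bar V_2$ is locally constant on $U(\Q_p)$. Hence $\W$ is open.

Let $F\in\W$ and $\ell\ne p$. By a theorem of Ochiai \cite{Ochiai}, the alternating sum of the traces of an element of $I$ on the $\ell$-adic cohomology of a smooth proper variety over $\Q_p$ is an integer that does not depend on $\ell\ne p$. The group $I$ acts trivially on the classes coming from $\PP^{n+1}$. So $P$ has the same character on $V_\ell$ as on $V_2$. Thus $V_\ell\otimes\bar\Q_\ell$ is also a multiplicity-free representation of $P$ whose constituents are permuted transitively by $I$. The same holds for $\bar V_\ell\otimes\bar\F_\ell$, because reduction modulo $\ell$ is a bijection on the irreducible representations of a finite $p$-group. An $I$-stable subspace is a sum of these constituents, so it is zero or the whole space.
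\end{proof}

\section{Linear groups with a transvection or a reflection}
\label{groups}

In this section $k$ is a field of characteristic $0$ or $\ell>2N$, and $V$ is an $N$-dimensional $k$-vector space with a nondegenerate alternating or symmetric form $(\ ,\ )$. Let $\g$ be the Lie algebra of the isometry group. As a module over that group, $\g$ is $\mathrm{Sym}^2V$ in the alternating case and $\wedge^2V$ in the symmetric case. In both cases we write $xy\in\g$ for the product of $x,y\in V$.

A {\sl Picard--Lefschetz element} is an isometry $x\mapsto x+a(x,\delta)\delta$ with $a\ne0$ and $\delta\ne0$. It is a transvection or a reflection, and we call $\delta$ its {\sl root}. We call a subgroup of $\GL(V)$ {\sl primitive} if its action on $V\otimes\bar k$ is irreducible and is not induced from a proper subgroup. The next lemma is a variant of Steinberg's theorem on exterior powers of reflection representations.

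\begin{lem}
\label{adjoint}
Let $\Gamma$ be a primitive group of similitudes of $V$ that contains a Picard--Lefschetz element. Then the adjoint action of $\Gamma$ on $\g$ is irreducible.
\end{lem}

\begin{proof}
We may assume that $k=\bar k$. The roots of the Picard--Lefschetz elements of $\Gamma$ span $V$. Join two roots by an edge if they are not orthogonal. The spans of the connected components are pairwise orthogonal, so $V$ is their direct sum, and $\Gamma$ permutes them. By primitivity the graph is connected. Hence, if a proper nonzero subspace is spanned by roots, some root outside it is not orthogonal to it. So we can choose, one vector at a time, a basis $\delta_1,\dots,\delta_N$ of roots whose graph is connected.

Let $\gamma_1,\dots,\gamma_N$ be corresponding elements of $\Gamma$, and let $\Gamma_0$ be the group they generate. A nonzero $\Gamma_0$-stable subspace of $V$ is not orthogonal to some $\delta_i$. It therefore contains $\delta_i$, and then all the $\delta_j$. So $V$ is an irreducible $\Gamma_0$-module. Then $V\otimes V$ is semisimple, by Chevalley's theorem in characteristic $0$ and by Serre's theorem \cite{SerreSS} in characteristic $\ell>2(N-1)$. Hence $\g$ is semisimple, and it suffices to show that every $\Gamma_0$-endomorphism $u$ of $\g$ is a scalar.

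The image of $\gamma_i-1$ on $\g$ is $\delta_iV$. For $i\ne j$ we have $\delta_iV\cap\delta_jV=k\delta_i\delta_j$. In the alternating case, the image of $(\gamma_i-1)^2$ is $k\delta_i^2$. So $u$ is diagonal in the basis of monomials $\delta_i\delta_j$. Suppose that $h\ne i$ and $(\delta_i,\delta_h)\ne0$, and that $\delta_i\delta_j$ and $\delta_h\delta_j$ are nonzero. Then $\delta_h\delta_j$ occurs in $\gamma_h(\delta_i\delta_j)$ with nonzero coefficient, so $u$ has the same eigenvalue on these two monomials. Since the graph is connected, such moves connect all the basis monomials.
\end{proof}

For $k=\F_\ell$ let $\bar S$ be $\Sp(V)$ or $\Omega(V)$, according to the type of the form. This group is perfect, is simple modulo its center, and is generated by the isometries of order $\ell$.

\begin{lem}
\label{finite}
There are positive integers $J$ and $\ell_0$, depending only on $N$, with the following property. Let $k=\F_\ell$ with $\ell>\ell_0$, and let $\Gamma$ be as in Lemma \ref{adjoint}. If the $J$th power of some element of $\Gamma$ is not a scalar, then $\Gamma\supset\bar S$.
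\end{lem}

\begin{proof}
Suppose that the order of $\Gamma$ is prime to $\ell$. By Jordan's theorem, $\Gamma$ has an abelian normal subgroup whose index divides a number $J=J(N)$. By primitivity this subgroup consists of scalars, contrary to the hypothesis.

So $\Gamma$ has elements of order $\ell$. They are unipotent isometries, and by Lemma \ref{adjoint} their logarithms span $\g$. Hence the algebraic group $\mathbf G$ generated by the one-parameter subgroups $t\mapsto\exp(t\log x)$, for $x\in\Gamma$ of order $\ell$, is $\Sp$ or $\SO$. Nori's theorem \cite[Th. B]{Nori} says that, for $\ell$ large in terms of $N$, the elements of order $\ell$ in $\Gamma$ generate the same group as those in $\mathbf G(\F_\ell)$. That group is $\bar S$.
\end{proof}

We return to the groups $S_\ell$ of Section \ref{intro}. For $\ell\nmid 2p$ let $\bar S_\ell$ be the image of $S_\ell$ in $\GL(\bar V_\ell)$. The following argument is the one that Serre used for $\mathrm{SL}_2$ in \cite[Ch. IV]{SerreAb}.

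\begin{lem}
\label{adelic}
Let $H$ be a closed subgroup of $\prod_\ell S_\ell$. Suppose that its projection $H_\ell$ is open in $S_\ell$ for every $\ell$, and maps onto $\bar S_\ell$ for all large $\ell$. Then $H$ is open.
\end{lem}

\begin{proof}
Let $\ell>\max(2N,p)$. We first show that a closed subgroup $C\subset S_\ell$ that maps onto $\bar S_\ell$ equals $S_\ell$. Let $g=1+A\in C$ lift a nontrivial unipotent element. Then $A^{2N}\equiv0\pmod{\ell^2}$, and the binomial formula shows that $g^\ell$ is trivial modulo $\ell$ but not modulo $\ell^2$. The successive quotients of the congruence subgroups of $S_\ell$ are copies of the adjoint representation of $\bar S_\ell$, which is irreducible. So $C$ fills up the first of these quotients. Taking $\ell$th powers, we see that it fills up all of them. Hence $C=S_\ell$.

In particular, $H_\ell=S_\ell$ for all large $\ell$. The only nonabelian composition factor of such an $H_\ell$ is the simple quotient $Q_\ell$ of $\bar S_\ell$, and the groups $Q_\ell$ are pairwise nonisomorphic. The orders of the finitely many remaining $H_{\ell'}$ involve only finitely many primes. So for large $\ell$ the group $Q_\ell$ is not a composition factor of any $H_{\ell'}$ with $\ell'\ne\ell$. It is then not a composition factor of the image of $H$ in $\prod_{\ell'\ne\ell}S_{\ell'}$, and so it is one of the kernel $H\cap S_\ell$. This kernel is normal in $S_\ell$. It therefore maps onto $\bar S_\ell$, and so equals $S_\ell$.

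Thus $H$ contains the product of all but finitely many $S_\ell$, and we may assume that there are only finitely many factors. Intersect $H$ with a product of open pro-$\ell$ subgroups of the $S_\ell$. The intersection is pronilpotent, so it is the product of its projections, each of which is open.
\end{proof}

\section{Proof of main results}
\label{proofs}

\begin{lem}
\label{PL}
Let $F\in U(\Q)$ be an integral form and let $r$ be a prime that divides $\disc(F)$ exactly once. Then for every $\ell\ne r,p$ the group $G_\ell$ contains a Picard--Lefschetz element. If $\ell>2N$, the same holds for its image in $\GL(\bar V_\ell)$.
\end{lem}

\begin{proof}
Let $Z$ be the strict henselization of the affine space of forms over $\Z$ at the point $F\bmod r$. The function $\disc$ is part of a regular system of parameters on $Z$, since it has valuation $1$ along the $\Z_r$-point $F$. The sheaf $T_\ell$ is lisse on the complement $Z^0$ of the divisor $\disc=0$. The generic point of this divisor has characteristic zero, so all ramification along it is tame. By Abhyankar's lemma \cite[Exp. XIII, Sect. 5]{SGA1}, $\pi_1(Z^0)$ is the Galois group of the tower of roots of $\disc$ of order prime to $r$. Both the inertia group at $r$, via the point $F$, and the inertia group at the generic point of the divisor map onto $\pi_1(Z^0)$.

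So $G_\ell$ contains the local monodromy of the complex family around the discriminant. By the Picard--Lefschetz formula this is $x\mapsto x\pm(x,\delta)\delta$, where $\delta$ is a vanishing cycle. If $n$ is even, then $(\delta,\delta)=\pm2$. If $n$ is odd, the vanishing cycles are conjugate up to sign and generate the middle integral cohomology, so $\delta$ is indivisible. In both cases $\delta$ is nonzero modulo every odd $\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
Call a prime $q$ {\sl good} if $q\nmid p\cdot\disc(F)$. For good $q$, the characteristic polynomial of the Frobenius element $\mathrm{Fr}_q$ on $V_\ell$ has rational coefficients and does not depend on $\ell\ne q$ \cite{WeilI}. Let $a_q$ be the trace. Hypothesis (iii) has two consequences.
\begin{itemize}
\item[(a)] Every coset of an open normal subgroup of $\Gal(\Q)$ contains Frobenius elements of infinitely many good $q$ with $a_q\ne0$.
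\item[(b)] For every $J\ge1$ there are infinitely many good $q$ for which $\mathrm{Fr}_q$ has eigenvalues $\alpha,\beta$ with $\alpha^J\ne\beta^J$.
\end{itemize}
Indeed, every open subgroup acts absolutely irreducibly on $V_p$. By Burnside's theorem each of its cosets spans $\mathrm{End}(V_p)$, and so contains an element of nonzero trace. An open subgroup of $S_p$ contains elements with eigenvalues as in (b). Both conditions are open, so Chebotarev's theorem applies.

\smallskip
{\sl Step 1. The group $G_\ell$ is primitive for every $\ell\ne p$.}
It is absolutely irreducible by Theorem \ref{local}. Suppose that it permutes transitively the summands of a nontrivial decomposition of $V_\ell\otimes\bar\Q_\ell$. Some element then fixes no summand. The trace vanishes on its coset modulo the kernel of the permutation action, which contradicts (a).

\smallskip
{\sl Step 2. The image $\bar G_\ell$ of $G_\ell$ in $\GL(\bar V_\ell)$ is primitive for all large $\ell$.}
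It is absolutely irreducible by Theorem \ref{local}. Let $\ell>nN+1$ be a good prime for which it is not primitive. Then $\Gal(\Q)$ acts transitively on a set of at least $2$ and at most $N$ summands of $\bar V_\ell\otimes\bar\F_\ell$. This permutation action is unramified at the good primes other than $\ell$. We claim that it is unramified at $\ell$ as well.

Wild inertia at $\ell$ acts trivially on the set, since $\ell>N$. Suppose that inertia has an orbit of length $h$. The sum of the summands in this orbit is induced from the subgroup of index $h$. So it is isomorphic to its twist by a tame character $\eta$ of order $h$. Thus $\eta$ is a ratio of two characters occurring in the semisimplification of $\bar V_\ell\otimes\bar\F_\ell$ as an inertia module.

We now use Serre's tame inertia conjecture, which follows in the case at hand from the work of Fontaine--Laffaille and Fontaine--Messing; see \cite{Caruso}. It says that, for good reduction over $\Q_\ell$, each character occurring in the dual of $H^n(X_{\bar\Q},\F_\ell)$ is a product of the fundamental characters of some level, with exponents in $[0,n]$. Passing to a common level $k$ with fundamental character $\omega_k$, we get
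$$\eta=\omega_k^{\,a},\qquad a=\sum_{i=0}^{k-1}n_i\ell^i,\qquad |n_i|\le n .$$
Now $\ell^k-1$ divides $ha$, while $|ha|\le Nn(\ell^k-1)/(\ell-1)<\ell^k-1$. So $a=0$ and $h=1$, as claimed.

By Hermite's theorem there are only finitely many permutation actions of degree $\le N$ that are unramified at all good primes. If Step 2 fails, one of them occurs for infinitely many $\ell$. By (a) there is a good $q$ such that $a_q\ne0$ and $\mathrm{Fr}_q$ has no fixed point in this action. Then $a_q\equiv0$ modulo infinitely many primes, which is absurd.

\smallskip
{\sl Step 3. The hypersurface has big $\ell$-adic monodromy for every $\ell$.}
For $\ell=p$ this is hypothesis (iii). Let $\ell\ne p$. One of the two primes in (ii) differs from $\ell$, so $G_\ell$ contains a Picard--Lefschetz element by Lemma \ref{PL}. By Step 1 and Lemma \ref{adjoint}, $\g$ is an irreducible $G_\ell$-module. The Lie algebra of $G_\ell$ is a submodule of $\Q_\ell\oplus\g$. So it either contains $\g$ or consists of scalars. In the second case an open subgroup of $G_\ell$ consists of scalars, contrary to (b). In the first case $G_\ell$, and hence also $G_\ell'$, contains an open subgroup of $S_\ell$.

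\smallskip
{\sl Step 4. Conclusion.}
Take $J$ from Lemma \ref{finite}, and fix one prime $q$ as in (b). For large $\ell$ the algebraic numbers $\alpha^J$ and $\beta^J$ remain distinct modulo the primes above $\ell$. So $\mathrm{Fr}_q^J$ is not a scalar on $\bar V_\ell$. By Step 2 and Lemmas \ref{PL} and \ref{finite}, $\bar G_\ell$ contains $\bar S_\ell$ for all large $\ell$. Since $\bar S_\ell$ is perfect, $G'_\ell$ maps onto it. Lemma \ref{adelic}, applied to $H=G'$, finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The hypersurface $\disc=0$ is dominated by a vector bundle over $\PP^{n+1}$, so it has a smooth rational point $F_0$. We may take $F_0$ integral. Choose an integral form $F_1$ such that the derivative of $\disc$ at $F_0$ in the direction $F_1$ is nonzero. Choose two primes $r_1,r_2\ne p$ that do not divide this derivative. Then $r_i$ divides $\disc(F)$ exactly once whenever $F\equiv F_0+r_iF_1\pmod{r_i^2}$.

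The set $\W$ is open and stable under scaling, so it contains a residue class of integral forms modulo some power $p^k$. By the Chinese remainder theorem, conditions (i) and (ii) of Theorem \ref{criterion} hold on a whole residue class modulo $p^kr_1^2r_2^2$. This class has positive density. By Theorem \ref{HIT} for the single prime $p$, condition (iii) fails only on a set of density zero.
\end{proof}

\section{Concluding remarks}
\label{conclude}

\begin{cor}
\label{tate}
Let $X=X_F$ be as in Theorem \ref{main}. Let $k\ge1$, and assume that $k<N$ if $n$ is even. Then, over every number field and for every prime $\ell$, the $\ell$-adic cohomology of $X^k$ is a semisimple Galois module and the Tate conjecture holds for $X^k$ in all codimensions.
\end{cor}

\begin{proof}
Algebraic projectors split the cohomology of $X^k$ into Tate twists of the spaces $V_\ell^{\otimes a}$ with $a\le k$. These are semisimple, because $V_\ell$ is irreducible under every open subgroup of $\Gal(\Q)$. A Tate class in such a summand is invariant under $\Sp(V_\ell)$ or $\SO(V_\ell)$. By classical invariant theory it is a linear combination of permuted tensor powers of the invariant form; for $\SO$ this uses $a<N$. The invariant form is the class of the primitive part of the diagonal of $X\times X$, which is algebraic.
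\end{proof}

\begin{cor}
\label{MT}
There is a Lefschetz pencil $F_0+tF_1$ over $\Q$ such that, for a set of positive integers $t$ of density one, the following holds. The hypersurface $X_{F_0+tF_1}$ has big adelic monodromy, the Hodge group of its primitive cohomology is the full group $\Sp$ or $\SO$, and it satisfies the Mumford--Tate conjecture for every prime $\ell$.
\end{cor}

\begin{proof}
Choose $F_0$ in the residue class found in the proof of Theorem \ref{main}, and choose $F_1$ divisible by the modulus. Such pairs are Zariski dense, so we may assume that they span a Lefschetz pencil. Conditions (i) and (ii) of Theorem \ref{criterion} hold for all integers $t$. Condition (iii) holds for a set of density one, by Theorem \ref{HIT}.

Baldi, Binyamini and Urbanik \cite[Th. 1.2]{BBU} prove that, in a Lefschetz pencil of hypersurfaces over a number field, the Mumford--Tate conjecture in the middle degree holds at any one fixed prime for a set of positive integers $t$ of density one. That is, the Hodge tensors and the Tate tensors span the same spaces. Apply this at the prime $p$. For $t$ in the intersection of the two sets, the Hodge tensors are exactly the invariants of $\Sp$ or $\SO$. The Hodge group is reductive, so it equals $\Sp$ or $\SO$.

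By Theorem \ref{criterion}, for every $\ell$ the identity component of the Zariski closure of $G_\ell$ is $\SO(V_\ell)$ if $n$ is even. If $n$ is odd it is the full group of symplectic similitudes, since the multiplier is a nonzero power of the cyclotomic character. In both cases this is the Mumford--Tate group.
\end{proof}

\begin{rem}
We have not proved that the forms in Theorem \ref{main} have density one, as Serre's conjectures predict; the condition $F\in\W$ has density less than one.

Some restriction on the degree is also inherent in our local method. In Lemma \ref{wildrep}, wild inertia has no invariants in the primitive cohomology. Suppose that this happens, for some $\ell\ne p$, for a smooth hypersurface $X$ of even dimension $n$ and arbitrary degree $d$ over $\Q_p$. Let $h$ be the hyperplane class. Then $H^n(X_{\bar K},\Z_\ell)^P=\Z_\ell h^{n/2}$ is an orthogonal direct summand of a unimodular lattice, so $d=(h^{n/2},h^{n/2})$ is prime to $\ell$. By \cite{Ochiai} the same holds for every $\ell\ne p$. Hence $d$ is a power of $p$.
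\end{rem}

\end{document}
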